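\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mlem}[thm]{Main Lemma}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\HH}{\hat H}
\newcommand{\LL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{Positively Curved Manifolds Just Below\\ Half the Maximal Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study closed $n$-manifolds with sectional curvature $\ge1$ and diameter $\ge\frac\pi2-\eps(n)$, assuming neither a lower bound on volume nor an upper bound on curvature. In the simply connected case we show that their cohomology is periodic in a range. If one ball of radius $\frac\pi2-\eps(n)$ is contractible in the manifold, then the universal cover is homeomorphic to a sphere or has the integral cohomology ring of a projective space.
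\end{abstract}

Grove and Shiohama proved that a closed Riemannian manifold with $\sec\ge1$ and diameter greater than $\pi/2$ is homeomorphic to a sphere ([GS]). The borderline case is settled by the

\medskip\noindent
{\bf Diameter Rigidity Theorem.} {\em A closed, simply connected manifold with $\sec\ge1$ and diameter $\ge\pi/2$ is homeomorphic to a sphere or isometric to a compact rank one symmetric space.}
\medskip

Gromoll and Grove ([GG]) proved this except for manifolds with the cohomology of the Cayley plane. Wilhelm's Radius Rigidity Theorem ([Wm]) removed the exception when the radius is $\ge\pi/2$, and Wilking ([Wi1]) removed it in general.

It remains to understand the class
$$\sec M\ge1,\qquad \operatorname{diam}M\ge\pi/2-\eps \eqno(*)$$
for small $\eps$; see the problems in [Gr]. The corresponding question for pinching has been answered. Manifolds pinched just below $1/4$ were treated by Berger ([Be]), Abresch and Meyer ([AM]), and Petersen and Tao ([PT]). Durumeric ([D]) allowed an arbitrary upper curvature bound when the injectivity radius is close to $\pi/2$. These arguments need an upper curvature bound and control of the injectivity radius. The class $(*)$ has neither, and it contains collapsing sequences.

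We obtain topological restrictions on all simply connected members of $(*)$. They are strongest under a hypothesis that, like the radius bound in [Wm], lies between a bound on the injectivity radius and a bound on the diameter.

\medskip\noindent
{\bf Contractible Ball Theorem.} {\em For each $n\ge2$ there is an $\eps(n)>0$ with the following property. Let $M$ be a closed Riemannian $n$-manifold with $\sec M\ge1$ in which some ball of radius $\pi/2-\eps(n)$ is contractible in $M$. Then the universal cover of $M$ either
\begin{description}
\item[(i)] is homeomorphic to $S^n$, or
\item[(ii)] has the integral cohomology ring of $\mathbb CP^{n/2}$, $\mathbb HP^{n/4}$ or $CaP^2$.
\end{description}}

The hypothesis holds if the injectivity radius at a single point is $\ge\pi/2-\eps(n)$. It holds in every compact rank one symmetric space with $\min\sec=1$, and thin spindles show that it does not bound the volume from below. In odd dimensions only (i) occurs.

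Call a compact connected manifold $U$ with boundary a {\em Poincar\'e complex of dimension $a$} if there are a local system $L$ of infinite cyclic groups and a class $\mu\in H_a(U;L)$ such that $\cap\mu:H^j(U;\LL)\to H_{a-j}(U;\LL\otimes L)$ is an isomorphism for all $j$ and all local systems $\LL$. It is {\em orientable} if $L$ is trivial. A disk bundle over a closed $a$-manifold is an example. With no hypothesis beyond $(*)$ we prove

\begin{thm}\label{dec}
For each $n\ge2$ there is an $\eps(n)>0$ such that a closed, simply connected $n$-manifold $M$ satisfying $(*)$ is homeomorphic to $S^n$ or is the union of two domains $U,U'$ with common boundary which are orientable Poincar\'e complexes of dimensions $a,a'$ with
$$a+a'\le n-1 .$$
In the second case there is an $e\in H^{n-a'}(M;\Z)$ such that
$$e\,\cup:H^j(M;\Z)\longrightarrow H^{j+n-a'}(M;\Z)$$
is an isomorphism for $0<j<n-a-1$. The same holds with $a$ and $a'$ interchanged.
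\end{thm}

\begin{cor}\label{high}
A closed $(m-1)$-connected $2m$-manifold, $m\ge2$, satisfying $(*)$ with $\eps=\eps(2m)$ is homeomorphic to a sphere or has the integral cohomology ring of a projective plane.
\end{cor}

In particular no metric on $S^m\times S^m$ satisfies $(*)$. Positively curved metrics on $S^2\times S^2$ are now known to exist by work of Brendle and Hung (see [CGS]).

We have not been able to derive the conclusion of the Contractible Ball Theorem from $(*)$ alone. For instance, Theorem \ref{dec} does not exclude $S^2\times S^4$. Our constants are not explicit.

In [GG] the manifold is built from two totally geodesic submanifolds, the dual sets. For a sequence in $(*)$ with $\eps\to0$, dual sets exist only in the limit, where they may be points. The following substitute for the submanifolds carries most of the weight.

\begin{mlem}\label{main}
Let closed $n$-manifolds $M_i$ with $\sec\ge1$ and diameter $\le\pi/2$ converge to $X$. Let $N\subset X$ be compact and nonempty, and suppose that $A=\{x\mid dist(x,N)=\pi/2\}$ is nonempty. Then, after passing to a subsequence, the small tubes about $A$ in $M_i$ are Poincar\'e complexes.
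\end{mlem}

The proof runs the soul construction of Cheeger and Gromoll ([CG], [Pe]) at every scale of the collapse. Rescaling to reach a nonnegatively curved limit is the method of Shioya and Yamaguchi ([SY], [Y]), who determined the local structure of collapse in dimensions $3$ and $4$. Our induction on a packing number descends from Gromov's Betti number estimate ([G]). Distance functions from part of the boundary were used in a soul construction for quotient spaces by Spindeler ([Sp]). The inequality $a+a'\le n-1$ and the periodicity follow ideas of Frankel ([Fr]) and Wilking ([Wi2]).

We write $|xy|$ for distance and $d_Z$ for the distance from a set $Z$. Gradient flows of semiconcave functions are used as in [P2] and [AKP].

There are five sections. The first two set up a homology theory for subsets of a limit space and the class of subsets to which we apply it. Section 3 contains the soul construction, and Section 4 the induction over scales. The results above are proved in Section 5.

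\section{Homology Near the Limit}

Sequences are indexed by a countable set with a nonprincipal ultrafilter. Limits and the words ``almost all'' refer to it, and $\prod$ denotes the ultraproduct. A construction that can be made with error $\delta$ for every $\delta>0$ can be made with errors $\delta_i\to0$. We call this the {\em diagonal argument}.

A {\em model} of a pointed Alexandrov space $(Y,o)$ is a sequence of complete pointed $n$-manifolds $(M_i,o_i)$ without boundary that converges to it and has $\sec\ge-\eps_i\ge-1$ on $B(o_i,R_i)$, where $R_i\to\infty$. It is {\em nonnegative} if $\eps_i\to0$. For compact $C\subset Y$ choose compact sets $C_i\to C$, and let $C_i^\delta$ be their $\delta$-neighborhoods.

Coefficients are sequences $\LL=(\LL_i)$ of local systems, defined near the sets under discussion. A statement without specified coefficients is meant for all of them. For any $W\subset Y$, consider sequences of singular chains in $M_i$ whose supports converge to a compact subset of $W$, and identify sequences that agree for almost all $i$. They form a chain complex, which defines $\HH_*(W)$ and $\HH_*(W,W')$. For compact $C$ put
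$$\HH^*(C)=\varinjlim_{\delta}\ \prod H^*(C_i^\delta).$$

Chains can be subdivided until the diameters of their simplices tend to $0$. This gives excision, Mayer--Vietoris sequences for relatively open covers, and, for a compact subset $C$ of a closed set $K$, cap products
$$\HH^j(C)\otimes\HH_d(K,K\sm C)\longrightarrow\HH_{d-j}(K,K\sm C).$$
The groups $\HH_j$ vanish for $j>n$. The group $\HH_*(K,K\sm C)$ is the direct limit of the corresponding groups of the compact neighborhoods of $C$. The image of a class in $\HH_*(K,K\sm x)$ is its {\em germ} at $x$.

For $x\in Y$ and small $r>r'>0$, the function $d_{x_i}$ has no critical values in $[r',r]$ for almost all $i$. So $\HH_*(x)$ and $\HH^*(x)$ are the ultraproducts of the homology and cohomology of the balls $B(x_i,r)$.

\begin{dfn}
A point $x$ of a closed set $K$ is {\em null} if $\HH_*(K,K\sm x)=0$. It is {\em good of dimension $d$} if there are a system $L$ of infinite cyclic groups and a class $\mu\in\HH_d(K,K\sm x;L)$, called a {\em generator}, such that
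$$\cap\mu:\HH^j(x;\LL)\longrightarrow\HH_{d-j}(K,K\sm x;\LL\otimes L)$$
is always an isomorphism. We call $K$ {\em locally Poincar\'e} at $x$ if the germs of a generator at all nearby points are also generators.
\end{dfn}

At a good point the local homology vanishes above degree $d$. Any two generators differ by a unique isomorphism of their coefficient systems.

\begin{lem}\label{glue}
\begin{description}
\item[(i)] If $Z\subset K$ is a closed set of null points and $W$ is open in $K$, then $\HH_*(W\sm Z)\cong\HH_*(W)$.
\item[(ii)] If $K$ is locally Poincar\'e of dimension $d$ along a compact set $C$, there is a class $\mu\in\HH_d(K,K\sm C;L)$ whose germs are generators, and $\cap\mu:\HH^j(C;\LL)\to\HH_{d-j}(K,K\sm C;\LL\otimes L)$ is an isomorphism.
\item[(iii)] An inclusion $C\subset C'$ of compact connected sets that induces isomorphisms on $\HH_*$ also does so on $\HH^*$.
\end{description}
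\end{lem}

\begin{proof}
(i) Suppose $\HH_j(K,K\sm C)\ne0$ for some compact $C\subset Z$, and take $j$ maximal. By Mayer--Vietoris, a nonzero class of degree $j$ stays nonzero on one member of any finite compact cover of $C$. This is impossible, since its germs vanish. So all these groups vanish. If $W'$ is open with compact closure in $W$, apply this to $Z\cap\overline{W'}$ and $Z\cap\partial W'$. Excision gives $\HH_*(W',W'\sm Z)=0$, and we pass to the limit over $W'$.

(ii) The argument just given shows that the groups vanish above degree $d$, and that classes of degree $d$ are determined by their germs. The local coefficient systems glue by uniqueness, and the generators then glue by Mayer--Vietoris. Now $\cap\mu$ is a transformation between two continuous Mayer--Vietoris theories on the compact subsets of $C$, and it is an isomorphism on points. Such a transformation is an isomorphism ([S]).

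(iii) Use the group ring of the fundamental group of a fixed neighborhood of $C_i'$ as coefficients. By the diagonal argument, for each $\delta$ there is a $\delta'$ such that the inclusion of the pair of $\delta'$-neighborhoods into the pair of $\delta$-neighborhoods is zero on homology for almost all $i$. By the universal coefficient spectral sequence, a composition of $j+1$ such inclusions is zero on $H^j$.
\end{proof}

\section{Attracting Sets}

A homotopy of a subset of $Y$, starting at the inclusion, is {\em liftable} if on each compact subset it is the limit of homotopies in $M_i$ that start at the inclusion. Such homotopies act on $\HH_*$ in the usual way. A function is {\em admissible} if it is locally a limit of uniformly Lipschitz, uniformly semiconcave functions on $M_i$. Distance functions are admissible where they are positive. Gradient flows of admissible functions are liftable ([P2]).

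We call a set {\em convex} if any two of its points are joined by some shortest path inside it.

\begin{dfn}
A nonempty, closed, convex set $K\subset Y$ is {\em attracting} if for some $r\in(0,\infty]$ there are a Lipschitz retraction $\pi$ of its $r$-neighborhood onto $K$ and homotopies $h_i$ in $M_i$, starting at the inclusion, with the following property. If $y_i\to y$ and $d_K(y)<r$, then $h_i(y_i,1)\to\pi(y)$, and every limit $y'$ of points $h_i(y_i,t_i)$ satisfies
$$|y'k|\le|yk|\qquad\mbox{for all $k\in K$ with $|yk|<r$}.$$
If $r=\infty$, we call $K$ {\em globally attracting}.
\end{dfn}

\begin{lem}\label{flow}
Let $K$ be attracting and $f$ admissible. The gradient flow $\Psi$ of $f|_K$ in the Alexandrov space $K$ is liftable. If $f|_K$ is concave and attains its maximum on $K_1$, then $K_1$ is attracting. It is globally attracting if $K$ is and $f$ is admissible everywhere.
\end{lem}

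\begin{proof}
Let $\Phi$ be the gradient flow of $f$ in $Y$. For nearby $x,k\in K$ and small $\tau$, both $x'=\Psi_\tau x$ and $x'=\pi\Phi_\tau x$ satisfy
$$|x'k|^2\le(1+C\tau)|xk|^2+2\tau\bigl(f(x)-f(k)\bigr)+C\tau^2 .$$
Apply this alternately to the points $(\pi\Phi_\tau)^jx$ and $\Psi_{j\tau}x$. The terms in $f$ cancel up to $O(\tau^2)$ at each step, so on bounded time intervals the two points stay $O(\sqrt\tau)$ apart. The diagonal argument lifts $\Psi$.

If $f|_K$ is concave, then $\Psi_t$ is $1$-Lipschitz, does not increase the distance to any point of $K_1$, and converges to a retraction onto $K_1$. Follow $\pi$ by this deformation.
\end{proof}

Let $Y=C(\Sigma)$ be a cone with a nonnegative model. For closed $N\subset\Sigma$ put
$$N'=\{\xi\in\Sigma\mid\angle(\xi,\eta)\ge\pi/2\mbox{ for all }\eta\in N\},\qquad b_N(x)=\max\bigl(0,\max_{\eta\in N}\ip x\eta\bigr).$$
Here $\emptyset'=\Sigma$ and $C(\emptyset)=\{o\}$. The function $-b_N$ is concave and admissible, being a limit of distance functions from far away. So $C(N')=\{b_N=0\}$ is globally attracting.

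The flows of $|x|^2/2$ and $-b_\Sigma$ are radial. Hence every subcone $K$ satisfies $\HH_*(K)\cong\HH_*(o)$ and $\HH_*(K,K\sm\bar B(o,R))\cong\HH_*(K,K\sm o)$. In particular a generator at $o$ has a germ at every point of $K$.

A convex cone splits as $K=\R^k\times K_*$, where $K_*$ contains no line, and $Y$ splits accordingly. If $K$ is globally attracting, so is $K_*$, by Lemma \ref{flow}. The following statement is the heart of the paper. It is proved in Section 4.

\begin{prop}\label{P}
In a cone with a nonnegative model, every globally attracting subcone $K=\R^k\times K_*$ has {\em property} (P). This means that one of the following holds.
\begin{description}
\item[(a)] The vertex is null in $K$, and each class in $\HH_*(K_*;\F)$ comes from a single point of $K_*\sm o$.
\item[(b)] The vertex is good in $K$, and for every sequence of primes $p=(p_i)$, the generator mod $p$ has nonzero germ at every point of $K$.
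\end{description}
\end{prop}

We record two ways of passing (P) from one cone to another.

\begin{lem}\label{slice}
For a cube or point $I\subset\R^k$ and compact $C\subset K_*$ there are natural isomorphisms
$$\HH_j(K,K\sm(I\times C))\cong\HH_{j-k}(K_*,K_*\sm C),$$
compatible with cap products up to sign. Hence $K$ has {\rm(P)} if and only if $K_*$ does.
\end{lem}

\begin{proof}
It suffices to split off one line at a time. Its coordinate function and the negative of it are admissible, so the contraction of an interval to a point is liftable. Put $H=\HH_*(K_*,K_*\sm C)$ and $W=\R\times(K_*\sm C)$. Then $\HH_*(K,W)\cong H$, and by excision $\HH_*(K\sm(I\times C),W)\cong H\oplus H$. The inclusion induces the sum map. Now use the exact sequence of the triple.
\end{proof}

\begin{lem}\label{enlarge}
Let $K=C(A)\subset K^+=C(A^+)$ be globally attracting. Suppose $K$ contains no line and $A^+\cap A'=\emptyset$. If $K^+$ has {\rm(P)}, then so does $K$.
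\end{lem}

\begin{proof}
The set $\{b_A>0\}$ is the union of the balls $B(k,|k|)$, $k\in K$. So it is preserved by the attracting homotopies of both cones, which deform it onto $K\sm o$ and onto $K^+\sm o$. Hence $(K,K\sm o)\subset(K^+,K^+\sm o)$ induces isomorphisms on $\HH_*$. In case (a), the retraction onto $K$ sends a point of $K^+\sm o$ to a point of $K\sm o$. In case (b), a germ that is nonzero in $K^+$ is nonzero in $K$.
\end{proof}

Finally we discuss blow-ups. Let $K$ be attracting, $x\in K$ and $r_j\to0$. The manifolds $r_j^{-1}M_i$, with the limit taken first in $i$ and then in $j$, are a nonnegative model of $T_xY$. The rescaled retractions and homotopies show that $T_xK$ is globally attracting.

A chain over $T_xK$ is a family of chains of the original model lying within $o(r_j)$ of $K$, and it can be pushed into $K$ by moving it $o(r_j)$. The flow of $d_x$ in $K$ shows that $\HH_*(K,K\sm\bar B(x,r))\cong\HH_*(K,K\sm x)$ for small $r$. Therefore
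$$\HH_*(T_xK,T_xK\sm o)=\prod_j\HH_*(K,K\sm x),\qquad\HH^*(o)=\prod_j\HH^*(x),$$
where the coefficients may depend on $j$. It follows that $x$ is null or good in $K$ exactly when $o$ is null or good in $T_xK$, and that the generators correspond.

\section{Removing Null Points}

We use four facts about a finite dimensional Alexandrov space $K$.
\begin{itemize}
\item Regular points are dense, and a shortest path between two of them consists of regular points ([P1]).
\item A closed set $E$ is {\em extremal} if, for $p\notin E$, every local minimum of $d_p|_E$ is a critical point of $d_p$. An extremal set is a locally finite union of primitive ones ([PP]).
\item In a $k$-dimensional primitive extremal set $E$, the points with $T_xE=\R^k$ are dense. At such a point $T_xK=\R^k\times K_*$, where $K_*$ contains no line ([F], Theorem 1.1 and Section 3).
\item If $K$ is nonnegatively curved and $Z$ is a union of primitive extremal sets of codimension one, then $d_Z$ is concave ([Pe], [Wo]; see [Sp], Lemma 2.30).
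\end{itemize}

\begin{prop}\label{null}
Let $K$ be attracting, and suppose that all its tangent cones have {\rm(P)}. Then the set $Z$ of null points is closed and is a union of primitive extremal sets of codimension one, and $K$ is locally Poincar\'e off $Z$.
\end{prop}

\begin{proof}
Every point is null or good, and regular points are good.

{\em Step 1: A generator $\mu$ at a good point $x$ has nonzero germs mod $p$ on a neighborhood of $x$ that does not depend on $p$.}

Let $\mu$ be defined on $\bar B(x,10r)$, and suppose that a germ mod $p$ vanishes in $B(x,r)$. Then it vanishes at a regular point. For $q$ near a regular point, $d_q$ has no critical points in a punctured ball of uniform radius. By Lemma \ref{flow}, the germ at $q$ then determines the class on that ball. So the vanishing propagates along shortest paths to all regular points of $B(x,r)$.

Now take regular points $q_j$ that converge in the blow-up to a regular point $q$ of $T_xK$. A strainer at $q$ shows that $d_{q_j}$ has no critical points in a punctured ball of radius $\delta r_j$, with $\delta$ fixed. So $\mu$ vanishes mod $p$ on these balls, and its germ at $q$ in the blow-up is zero. This contradicts (b).

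It follows that $Z$ is closed. Let $d$ be the largest dimension of a good point, and let $O$ be the set of good points of dimension $d$. If $x\in O$, Step 1 shows that each nearby point $y$ lies in $O$. The germ of $\mu$ at $y$ is $u\cap\mu_y$, where $\mu_y$ is a generator and $u$ has degree $0$. No sequence of primes divides $u$, so $u$ is a unit. Thus $O$ is open and $K$ is locally Poincar\'e on $O$. Put $E=K\sm O$.

{\em Step 2: $E$ is extremal.}

Let $x$ be a local minimum of $d_p|_E$, and put $r=|px|$. Suppose $x$ is not critical for $d_p|_K$. Choose $\eps$ so that on $B(x,3\eps)$ the gradient is bounded away from zero and $\{d_p<r\}\subset O$. By Lemma \ref{glue} the set
$$C=K\cap\bar B(x,2\eps)\cap\{d_p\le r-\delta\}$$
carries a fundamental class $\nu$ mod $2$. For small $\delta$, the time $\eps$ flow of $d_p$ moves $K\sm C$ off $\bar B(x,\delta)$. It therefore sends $\nu$ to a class $\nu'\in\HH_d(K,K\sm\bar B(x,\delta);\F)$.

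Let $q$ lie on a shortest path from $p$ to $x$, with $|qx|=\delta$. The tracks of $K\sm C$ miss $q$, so $\nu'$ has nonzero germ there. Since $[q,x)\subset O$, its germ is nonzero along $[q,x)$, and hence at $x$. So $x$ is good of dimension $\ge d$, a contradiction.

{\em Step 3: $E=Z$, and $E$ has pure codimension one.}

The points $x\in E$ with $T_xE=\R^k$ and $T_xK=\R^k\times K_*$ are dense in each primitive part of $E$. Since $Z$ is closed, it suffices to show that such an $x$ is null and that $K_*$ is a ray. Note that $K_*\ne\{o\}$, because $E\ne K$.

Let $S$ be the unit sphere of $K_*$ and put $s=d-k$. The fundamental classes of compact subsets of $O$ pass to the blow-up. By Lemma \ref{slice} they give a class
$$\nu\in\HH_s(K_*,K_*\sm S;\F)\cong\HH_{s-1}(K_*\sm o;\F)$$
with nonzero germ at every point of $S$. The isomorphism holds because the open unit ball of $K_*$ has the homology of $K_*$.

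Suppose $x$ is good, of dimension $d'<d$. Then $\HH_j(K_*,K_*\sm o)\cong\HH^{d'-k-j}(o)$ with $\F$ coefficients. This group vanishes for $j=s$. It also vanishes for $j\le0$, by connectedness, and so $\HH_{s-1}(K_*;\F)=0$. The exact sequence of the pair gives $\nu=0$, which is false.

So $x$ is null, and $\HH_*(K_*\sm o)\cong\HH_*(K_*)$. By (a), the class $\nu$ comes from a cycle over one point of $K_*\sm o$. The track of this cycle under the radial flow represents $\nu$ in $\HH_s(K_*,K_*\sm S)$ and lies over a single ray. Hence $S$ is a point.
\end{proof}

Suppose now that $K$ is nonnegatively curved. A {\em soul step} replaces $K$ by the maximum set $K_1$ of a concave function $f\ge0$, where either $f$ is admissible or $f=d_Z$ with $Z\neq\emptyset$ as in Proposition \ref{null}. By Lemma \ref{flow}, $K_1$ is attracting. In the case $f=d_Z$ we first push chains off $Z$ by Lemma \ref{glue}(i) and then use the flow. In both cases
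\begin{equation}\label{step}
\HH_*(K_1\cap W)\cong\HH_*(K\cap W)
\end{equation}
for every open set $W$ that is preserved by the flow, including its limit at time $\infty$. Examples are $W=Y$ and unions of balls centered in $K_1$.

A step with $f=d_Z$ lowers the dimension. So if (P) holds at every stage and every maximum is attained, finitely many steps lead to a set $S$ that is locally Poincar\'e everywhere.

\begin{cor}\label{cpt}
Assume Proposition \ref{P}. If $K$ is compact, attracting and nonnegatively curved, then there is a class $\mu\in\HH_d(K;L)$ such that $\cap\mu:\HH^j(K;\LL)\to\HH_{d-j}(K;\LL\otimes L)$ is always an isomorphism.
\end{cor}

\begin{proof}
Apply Lemma \ref{glue}(ii) to $S$. By (\ref{step}) and Lemma \ref{glue}(iii), the inclusion $S\subset K$ induces isomorphisms on $\HH_*$ and $\HH^*$. In particular $L$, which is classified by an element of $\HH^1(S;\F)$, extends over $K$.
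\end{proof}

\section{Changing the Scale}

In this section we prove Proposition \ref{P}. Let $l\le n$ be the dimension of the Euclidean factor of the ambient cone $C(\Sigma)$. We use downward induction on $l$.

For fixed $l$ it is enough to treat cones $K=C(N')$ that contain no line. Indeed, if $C(N')=\R^k\times K_*$, then $K_*$ is of the same form, so Lemma \ref{slice} gives (P) for all cones $C(N')$. Lemma \ref{enlarge} with $A^+=A''$ then gives it for all $C(A)$ without lines, and Lemma \ref{slice} gives the general case.

Let $m(N)$ be the largest number of points of $N\cup N'$ with mutual distances $\ge\pi/3$. It is bounded in terms of $n$, and we use a second downward induction on it. So fix $N$, put $B=N'$, and assume that $K=C(B)$ contains no line. We usually omit the index $i$.

\subsection*{The center and the scale}

Choose $T_i\to\infty$ slowly. For $\zeta\in\Sigma$ choose $z(\zeta)\in M_i$ approximating $T_i\zeta$, using finitely many points for each $i$. By Toponogov's theorem there are $\kappa=\kappa_i\to0$ such that on $B(o_i,10)$:
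\begin{itemize}
\item each function $-d_{z(\zeta)}$ has Hessian $\ge-\kappa$ in the barrier sense;
\item any directions $u,u'$ toward $z(a)$ and $z(\eta)$, with $a\in B$ and $\eta\in N$, satisfy $\ip u{u'}\le\kappa$.
\end{itemize}
Put $c=\kappa^{1/4}$. For a center $y\in\bar B(o_i,1)$ define $\rho=d_y$, $b_z=|yz|-d_z$, and
$$\beta=\max\bigl(0,\max_{a\in B}b_{z(a)}\bigr),\qquad\beta'=\max\bigl(0,\max_{\eta\in N}b_{z(\eta)}\bigr).$$
If $0<\rho(x)\le5$, and $u$ and $w$ are directions from $x$ to $z$ and to $y$, then the Hessian bound gives
\begin{equation}\label{ang}
\ip uw\le-b_z(x)/\rho(x)+3\kappa .
\end{equation}

Call $x$ {\em exceptional} for $y$ if $0<\rho(x)<5$, $\beta'(x)<c\rho(x)$ and $\beta(x)<\rho(x)/2$. Let $\lambda(y)$ be the supremum of $\rho$ over the exceptional points, or $0$ if there are none. This function is lower semicontinuous. Also $\lambda(o_i)\to0$, because $b_B(x)=|x|$ on $K=\{b_N=0\}$.

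Choose $y$ to minimize $\lambda(y)+\lambda(o_i)^{1/2}|yo_i|$, taking $y=o_i$ if $\lambda(o_i)=0$. Put $\lambda=\lambda(y)$. Then $y\to o$ and $\lambda\to0$, and
\begin{equation}\label{pick}
\lambda(w)\ge(1-o(1))\lambda\qquad\mbox{whenever }|wy|=O(\lambda).
\end{equation}
If $\lambda(y)=0$, we instead take $\lambda>0$ so small that $(\lambda^{-1}M_i,y)$ converges smoothly to $\R^n$. We call this the {\em smooth case}.

In either case $(\lambda^{-1}M_i,y)$ is a nonnegative model of a space $Y$, and no point with $\rho>\lambda$ is exceptional. By (\ref{ang}), $\rho$ has no critical values in $(\lambda,5)$. So the balls of radius between $2\lambda$ and $4$ are all isotopic to $D=B(y,4)$. Thus $\prod H_*(D)$ is the homology of both $K$ and $Y$, and we may take all coefficients from $D$.

\subsection*{Comparing the two scales}

Put
$$Q=\{x\in D\mid\beta'\le c\lambda+c^2\beta\},\qquad Q^t=Q\cap\{\beta\ge t\}.$$
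The absence of exceptional points gives
\begin{equation}\label{two}
\beta\ge\rho/2\ \mbox{ on }Q\cap\{\rho\ge2\lambda\},\qquad\beta'\ge c^2\rho/2\ \mbox{ where }\beta'\ge c\lambda+c^2\beta .
\end{equation}
Let $b$ be the limit of $\beta/\lambda$ on $Y$, and let $K_0\subset Y$ be the limit of $\{\beta'\le c\lambda\}$.

Moving toward $y$ lowers $\beta'$ proportionally, up to an error $O(\kappa\lambda^2)$. So $K_0$ is unchanged if the level $c\lambda$ is multiplied by $1+o(1)$. Consequently $K_0$ is convex and is also the limit of $Q$. By (\ref{two}), $b$ is proper on $K_0$.

\begin{lem}\label{transfer}
The set $K_0$ is globally attracting. For $t\ge2$ there are isomorphisms, compatible with cap products by $H^*(D)$,
$$\HH_*(K,K\sm o)\ \cong\ \prod H_*(Q,Q^1)\ \cong\ \HH_*(K_0,K_0\cap\{b>t\}).$$
\end{lem}

\begin{proof}
First we show that $Q^{t'}$ is a deformation retract of $Q^t$ for $2\lambda\le t\le t'\le1$. At a point of $Q$ with $2\lambda\le\beta\le1$, let $v$ be the shortest vector in the convex hull of the directions $u$ to the points realizing $\beta$. Let $w$ be a direction to $y$. By (\ref{ang}) and (\ref{two}), $|v|\ge\frac13$. So $V=v+\frac1{20}w$ satisfies $\ip Vu\ge\frac19-\frac1{20}$ for all these $u$. Where $\beta'=c\lambda+c^2\beta$, the directions $u'$ to the points realizing $\beta'$ satisfy $\ip V{u'}\le\kappa-c^2/60<0$. A partition of unity gives a vector field that increases $\beta$ and preserves $Q$, as required.

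Next consider the gradient flow of $-\beta'$. It satisfies
\begin{equation}\label{evi}
\tfrac{d}{dt}\tfrac12|xk|^2\le\beta'(k)-\beta'(x)+\tfrac\kappa2|xk|^2 .
\end{equation}
Taking $k=y$ shows that points with $\rho=O(\lambda)$ reach $\{\beta'\le c\lambda\}$ in time $O(\lambda/c)$. Over this time the flow, stopped at that level, has Lipschitz constant $1+o(1)$. Together with (\ref{evi}), this shows that $K_0$ is globally attracting.

Outside $Q$ the flow has speed at least $c^2/3$, by (\ref{ang}) and (\ref{two}). So it decreases $\beta'$ at rate at least $c^4/9$, while it decreases $\beta$ at rate at most $\kappa$. Hence $\beta'-c^2\beta$ strictly decreases, and stopping the flow on $Q$ gives a deformation retraction.

This retraction moves points within $o(\lambda)$ of $K_0$ by $o(\lambda)$. It also moves points within $o(1)$ of $K$ by $o(1)$. To see this, apply (\ref{evi}) with $k=y$, or with $k$ on a shortest path from $y$ to $z(a)$, $a\in B$. Such a $k$ has $\beta'(k)\le5\kappa$, whereas $\beta'\ge c^2\rho/2$ outside $Q$.

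So at both scales, chains over the limit of $Q$ can be pushed into $Q$ without changing their limit supports. By excision, the two outer groups in the lemma are direct limits of groups $\prod H_*(Q,Q^{t'})$ with $2\lambda\le t'\le1$. We have shown that these are all the same.
\end{proof}

\subsection*{The soul at the small scale}

Choose a finite set $N_0\subset N$ such that $N_0\cup B$ contains $m(N)$ points at mutual distances $\ge\pi/3$. Since $K$ contains no line, we may also arrange that no unit vector of the Euclidean factor is orthogonal to all of $N_0$.

For $\eta\in N_0$, the limit $b_\eta$ of $b_{z(\eta)}/\lambda$ is convex on $Y$ and nonpositive on $K_0$. Starting from $K_0$, perform soul steps with the functions $-b_\eta$, one after another. Then continue with steps of the form $d_Z$. Call the resulting sets $K_0\supset K_1\supset\cdots$. Lemma \ref{progress} below shows that the steps $d_Z$ are available.

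A nonnegative concave function does not decrease along rays. Hence
\begin{equation}\label{rays}
\mbox{every ray of $K_0$ that starts in $K_j$ stays in $K_j$.}
\end{equation}
Along a shortest path to $z(a)$, $a\in B$, the function $\beta'$ grows at rate at most $\kappa$. So if such paths start at points $w_i\in\{\beta'\le c\lambda\}$, their limit is a ray of $K_0$.

In particular, each $w\in K_j$ with $b(w)>0$ is the origin of a ray $\gamma\subset K_j$ along which $b$ grows at unit rate. For the function $f$ used on $K_j$ we get
$$db(\nabla f)\ge\ip{\nabla f}{\gamma'(0)}\ge df(\gamma'(0))\ge0 .$$
So all the flows preserve $\{b>t\}$, and (\ref{step}) applies to this set.

\begin{lem}\label{progress}
If the functions $b_\eta$, $\eta\in N_0$, are constant on $K_j$, then every tangent cone $T_wK_j=C(A)$ has {\rm(P)}.
\end{lem}

\begin{proof}
In the smooth case the cone is Euclidean, and each of its points has the homology of a point. A convex cone without lines is then either $\{o\}$, which is good, or is translated off its vertex by any of its nonzero vectors, and so satisfies (a). Lemma \ref{slice} finishes this case.

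Otherwise choose $w_i\to w$ in $\{\beta'\le c\lambda\}$. Shortest paths from $w_i$ to $z(\zeta)$ converge to a ray with some direction $\iota(\zeta)\in\Sigma_wY$. By Toponogov's theorem $\iota$ does not decrease distances. We have $\iota B\subset A$ by (\ref{rays}). We have $\iota N_0\subset A'$ because the $b_\eta$ are constant on $K_j$.

The map $\iota$ preserves antipodal pairs and the angles that their members make with other directions. So the Euclidean factor of $T_wY$ has dimension at least $l$. If the dimension is greater, we are done by induction. If it equals $l$, then no unit vector of that factor is orthogonal to all of $\iota N_0$. Put
$$N_w=\iota N_0\cup\bigl(A'\cap(\iota N_0)'\bigr).$$
Then $A\subset N_w'$ and $N_w'\cap A'=\emptyset$, and $C(N_w')$ contains no line. By Lemma \ref{enlarge} and the second induction, it is enough to show that $m(N_w)>m(N)$.

A point of $A'\cap(\iota N_0)'$ is at distance $\ge\pi/2$ from $\iota N_0\cup\iota B$. So we may assume that there is none, and then $N_w=\iota N_0$. By (\ref{pick}) there are exceptional points $x_i$ for the centers $w_i$ with $|w_ix_i|\ge\lambda/2$. Let $\xi$ be the limit direction of shortest paths from $w_i$ to $x_i$. The inequalities defining an exceptional point bound the comparison angles at $w_i$, and they give
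$$\angle(\xi,\iota N_0)\ge\pi/2,\qquad\angle(\xi,\iota B)\ge\pi/3 .$$
So $\xi\in N_w'$, and $m(N_w)>m(N)$.
\end{proof}

The construction therefore ends in one of two ways. Either some function fails to attain its supremum, or we reach a set $S$ that is locally Poincar\'e everywhere. We show that these alternatives give (a) and (b).

To return to the large scale we use the gradient flow $\Phi_\tau$ of $\rho^2/2$ in $M_i$. Put $\rho_0=\rho(x)$. While $e^\tau\rho_0\le1$, we have $\rho(\Phi_\tau x)\le e^\tau\rho_0$, and the flow expands distances by a factor at most $2e^\tau$. The Hessian bound gives $\frac d{d\tau}b_z\ge b_z-\kappa\rho^2/2$, and hence
\begin{equation}\label{up}
b_z(\Phi_\tau x)\ge e^\tau b_z(x)-\kappa(e^\tau-1)\rho_0 .
\end{equation}

\subsection*{A supremum is not attained}

Suppose this happens on $K_j$. The flow is $1$-Lipschitz, preserves $\{b>t\}$, and carries compact sets to infinity. So $\HH_*(K_j,K_j\cap\{b>t\})=0$. By (\ref{step}) and Lemma \ref{transfer}, the vertex of $K$ is null.

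Represent a class of $\HH_*(K;\F)=\prod H_*(D;\F)$ by a cycle over $K_j$, and let it flow. The diagonal argument gives representatives of diameter $O(\lambda)$, at distance $R_i\lambda$ from $y$, on which $\beta\ge\rho/3$. Here $R_i\to\infty$ and $R_i\lambda\to0$. Apply $\Phi_\tau$ with $e^\tau R_i\lambda=\frac12$. The diameters of the images tend to $0$, and by (\ref{up}) their limit point has $b_B>0$. The retraction onto $K$ sends it to a point of $K\sm o$. This proves (a).

\subsection*{A locally Poincar\'e set is reached}

For large $t$ the set $C=S\cap\{b\le t\}$ is compact, and it is the maximum set of $-\max(b,t)$ on $S$. So it has the homology of $S$, and hence that of $D$. By Lemma \ref{glue}(iii) it also has the cohomology of $D$, and its system $L$ extends over $D$. Lemma \ref{glue}(ii), (\ref{step}) and Lemma \ref{transfer} now show that the vertex of $K$ is good. Let $\mu$ be its generator, of dimension $d$.

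It remains to show that the germ of $\mu$ mod $p$ at a given point of $K\sm o$ is nonzero. After rescaling the original model, we may assume that the point is $\frac12a$ with $a\in B$. Let $\gamma_i$ be a shortest path from $y$ to $z(a)$, and let $\gamma\subset K_0$ be the limit ray.

By (\ref{rays}) and Toponogov's theorem, $d_S(x)=o(|xy|)$ as $x\to\infty$ in $K_0$. Fix a small $\delta>0$. For large $R$ choose $s\in S$ with $|s\gamma(R)|<\delta R$, and put
$$W=\bigcup_{k\in S}B\bigl(k,\tfrac12|ks|\bigr).$$
Then $W\cap S=S\sm s$, and $K_0\sm W\subset B(s,\delta R)$ if $R$ is large enough. By (\ref{step}), $\HH_*(K_0,K_0\cap W)\cong\HH_*(S,S\sm s)$. So $\mu$ mod $p$ is nonzero in $\HH_d(K_0,K_0\sm\bar B(s,\delta R))$.

Let $\sigma$ be a cycle of $(Q,Q^1)$ representing $\mu$ mod $p$. By Alexander duality in $M_i$, there is an $(n-d)$-chain $\omega$ in $B(s_i,2\delta R\lambda)$, with the dual coefficients, whose boundary misses $Q$ and whose intersection number with $\sigma$ is nonzero.

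Move $\omega$ by $\Phi_\tau$ until $e^\tau R\lambda=\frac12$. A point $x$ of $\partial\omega$ has $\beta'(x)>c\lambda$ and $\rho_0=O(\lambda)$. By (\ref{up}), the function $\beta'-c^2\beta$ at $\Phi_\tau x$ exceeds its initial value by at least
$$(e^\tau-1)\bigl(\beta'(x)-\kappa\rho_0-c^2\rho_0\bigr)\ge0 .$$
So $\partial\omega$ never meets $Q$. Also $\omega$ stays in $\{\rho<1\}$, away from $\partial\sigma$. Hence the intersection number does not change.

Since $\gamma_i$ is a flow line, the final chain lies within $5\delta$ of $\frac12a$. If the germ at $\frac12a$ were zero, $\sigma$ would be homologous in $Q$ to a chain that misses a fixed ball about $\frac12a$. For small $\delta$ this is a contradiction. So (b) holds, and Proposition \ref{P} is proved. \hfill$\square$

\section{Almost Dual Sets}

\begin{proof}[Proof of the Main Lemma]
Put $g_i=\cos d_{N_i}$. Along geodesics $g_i''+g_i\ge0$. So $A$, the zero set of the limit function, is convex. Choose $\delta_i\to0$ with $g_i\le\delta_i/4$ on $A_i$, and consider the gradient flow of $-g$, where $g=\max(g_i,\delta_i)$.

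Let $k\in A_i$ and $\ell=|xk|<1$. As long as $x$ is moving,
$$(\cos\ell)'\ge g(x)\cos\ell-g_i(k)\ge g(x)/4 .$$
So $\ell$ decreases, and $x$ stops after a finite time, during which $\int g\,dt\le4$. The distance $s$ between two flow lines satisfies $s'\le(g(x)+g(x'))\tan(s/2)$. So the resulting retractions are uniformly Lipschitz, and $A$ is attracting. By Corollary \ref{cpt}, it satisfies Poincar\'e duality for $\HH$.

Let $A'=\{d_A=\pi/2\}$, which contains $N$. A point $x\notin A\cup A'$ is at distance less than $\pi/2$ from both sets. The comparison angle at $x$ between nearest points of $A$ and $A'$ is therefore obtuse. So for each $\delta>0$ and almost all $i$, there is a vector field outside the $\delta$-tubes about $A_i$ and $A_i'$ that increases $d_{A_i}$ and decreases $d_{A_i'}$. Hence the small tubes about $A_i$ are isotopic to one smooth domain $U_i$, and $\HH_*(A)$ and $\HH^*(A)$ are the ultraproducts of the groups of $U_i$. If duality failed for almost all $U_i$, the offending local systems would form a sequence for which it fails for $A$.
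\end{proof}

To prove the remaining results it suffices to consider a sequence of closed, simply connected $n$-manifolds with $\sec M_i\ge1$, and points $p_i$ at distance $\ge\pi/2-\eps_i$ from some other point, where $\eps_i\to0$. By [GS] we may assume that $\operatorname{diam}M_i\le\pi/2$. In the limit put
$$A'=\{d_p=\pi/2\},\qquad A=\{d_{A'}=\pi/2\}.$$
These sets are nonempty, each is the set of points at distance $\pi/2$ from the other, and $p\in A$.

The vector field above splits $M=M_i$ into two domains $U,U'$ with common boundary, isotopic to the small tubes about $A_i$ and $A_i'$. They are Poincar\'e complexes, of dimensions $a$ and $a'$ say. Since $d_p<\pi/2$ on the compact set $A$,
\begin{equation}\label{inball}
\mbox{$U$ can be deformed into $B(p_i,\pi/2-\eps_i)$.}
\end{equation}

\begin{lem}\label{frankel}
$a+a'\le n-1$.
\end{lem}

\begin{proof}
Let $\theta=\theta(\delta)$ be the largest distance from $A$ on the set $\{\cos d_{A'}\le2\delta\}$. It tends to $0$ with $\delta$. On $\{\cos d_{A'}=\delta\}$, the direction toward $A$ decreases $\cos d_{A'}$ at rate at least $\delta\cot\theta$. Fix a small $\delta$. Smoothing $(8\theta/\delta)\cos d_{A_i'}$ as in [GW], we obtain a function $\varphi$ and a tube $V=\{\varphi\le8\theta\}$, isotopic to $U$, with
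$$|\varphi|\le9\theta\ \mbox{ and }\ \operatorname{Hess}\varphi\ge-9\theta\ \mbox{ on }V,\qquad|\nabla\varphi|\ge3\ \mbox{ on }\partial V .$$
Construct $\varphi'$ and $V'$ in the same way about $A'$.

Let $\mathcal P$ be the space of paths $\gamma:[0,1]\to M$ from $V$ to $V'$. Let $\partial\mathcal P$ consist of those with an endpoint on $\partial V$ or $\partial V'$. With $\chi(t)=t+t^2$, define
$$F(\gamma)=\Bigl(\int|\dot\gamma|^2\Bigr)^{1/2}-\chi\bigl(\varphi(\gamma(0))\bigr)-\chi\bigl(\varphi'(\gamma(1))\bigr).$$
At each point of $\partial\mathcal P$ there is a variation that decreases $F$ and moves the boundary endpoints outward. If $\gamma$ is a geodesic, move them along $\nabla\varphi$ and $\nabla\varphi'$. Otherwise add a small multiple of this variation to one that lowers the energy.

A critical point of $F$ is a geodesic of length $\ell\ge1$ whose unit tangent $T$ satisfies $T(0)=-\chi'\nabla\varphi$ and $T(1)=\chi'\nabla\varphi'$. Consider the fields $P+hT$, where $P$ is parallel and normal and $h$ is affine. On them the Hessian of $F$ is at most
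$$-(\ell-O(\theta))|P|^2-(2-O(\theta))\bigl(h(0)^2+h(1)^2\bigr).$$
So every critical point has index at least $n+1$. Morse theory on spaces of broken geodesics ([M]), after a small perturbation of $F$, gives $H_j(\mathcal P,\partial\mathcal P)=0$ for $j\le n$.

On the other hand, $\mathcal P\to V\times V'$ is pulled back from a fibration over the simply connected space $M\times M$, and its fiber $\Omega M$ is connected. By Lefschetz duality, the first nonzero $\F$-homology of $(V\times V',\partial(V\times V'))$ is in degree $2n-a-a'$. It survives in the Serre spectral sequence. Hence $2n-a-a'\ge n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dec}]
We first check that $U'$ is orientable; the argument for $U$ is the same. If $a'\ge2$, then $H_2(M,U';\F)\cong H^{n-2}(U;\F)=0$ by Lemma \ref{frankel}, so $H_1(U';\F)=0$. If $a'=1$, then $H_0(U';L)\cong H^1(U';\Z)$ is torsion free, so $L$ is trivial. If $a'=0$, then $H^1(U';\F)=0$.

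Put $s=n-a'$. Let $\tau\in H^s(U',\partial U')=H^s(M,U)$ be Lefschetz dual to the fundamental class of the complex $U'$, and let $e$ be its image in $H^s(M)$. With any constant coefficients, multiplication by $e$ is the composition
\begin{equation}\label{gysin}
H^j(M)\longrightarrow H^j(U')\stackrel{\cup\tau}{\longrightarrow}H^{j+s}(M,U)\longrightarrow H^{j+s}(M).
\end{equation}
The middle map is an isomorphism, by the two dualities of $U'$. The first map is an isomorphism for $j<n-a-1$, because $H^q(M,U')\cong H_{n-q}(U)$ vanishes for $q<n-a$. The last map is an isomorphism for $j>0$, because $H^q(U)=0$ for $q>a$, and $s>a$.
\end{proof}

\begin{proof}[Proof of the Contractible Ball Theorem]
A contraction of the ball lifts to the universal cover, so we may assume that $M$ is simply connected. The ball is not all of $M$, so the discussion above applies with $p_i$ its center. By (\ref{inball}),
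\begin{equation}\label{zero}
H^j(M)\longrightarrow H^j(U)\quad\mbox{is zero for $j>0$, with any constant coefficients.}
\end{equation}
So the last map in (\ref{gysin}) is onto. The first map is onto for $j<a'$, by Lemma \ref{frankel}. Hence every class of degree strictly between $0$ and $n$ is divisible by $e$. The cohomology below degree $n$ is therefore spanned by the powers of $e$, over $\Z$ and over every field.

If $s=1$, then $e=0$. If $s\ge2$, there is no torsion, since torsion would produce mod $p$ classes in two consecutive degrees between $0$ and $n$. By Poincar\'e duality, $M$ is either a homology sphere or has cohomology ring $\Z[e]/(e^{r+1})$ with $r\ge2$.

In the first case $M$ is homeomorphic to $S^n$, by the solution of the Poincar\'e conjecture. In the second case $s\in\{2,4,8\}$, and $r=2$ if $s=8$, by the theorems of Adams and Adem ([H], Corollary 4L.10).
\end{proof}

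\begin{proof}[Proof of Corollary \ref{high}]
Label the two domains so that $a\le a'$. Then $a\le m-1$ by Lemma \ref{frankel}. Since $M$ is $(m-1)$-connected, (\ref{zero}) holds. The preceding proof applies, and the connectivity forces $r=2$.
\end{proof}

\end{document}
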